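\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\note}{\noindent {\bf Note.} \ }
\newcommand{\notes}{\noindent {\bf Notes.} \ }
\newcommand{\pf}{\noindent {\bf Proof.} \ }
\newcommand{\qed}{\hfill $\square$ \medskip}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\dd}{\mathfrak d}
\newcommand{\p}{\mathfrak p}
\newcommand{\n}{\mathfrak n}
\newcommand{\lag}{\mathfrak l}
\newcommand{\C}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\Ad}{\operatorname{Ad}}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}

\begin{document}

\title{A classification of Poisson structures on flag varieties
and on wonderful compactifications}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X=G/P$ be a flag variety of a complex simple group, of Picard number
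at least three. We prove that every Poisson structure on $X$ is homogeneous
with respect to exactly one Poisson-Lie structure on $G$. The bound three is
sharp. Hence all Poisson structures on $X$ are described by Belavin-Drinfeld
data and quasi-Frobenius subalgebras. We also prove that every formal
noncommutative deformation of $X$ comes from a unique quantum group.
Analogous results are obtained for the wonderful compactification of a simple
group of rank at least three.
\end{abstract}

Let $G$ be a complex simple algebraic group of adjoint type with Lie algebra
$\g$. Once a Poisson-Lie structure on $G$ is chosen, Drinfeld's theorem
\cite{Dr93} expresses Poisson homogeneous $G$-spaces in terms of Lagrangian
subalgebras of the double. For the Sklyanin bracket these subalgebras were
classified by Karolinsky \cite{Kar}. In this theory the Poisson-Lie symmetry
is a hypothesis, and one would like to know how many Poisson structures it
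leaves out.

Now let $X$ be a flag variety of $G$, or the wonderful compactification of
$G$. These are Fano varieties, and finding all Poisson structures on a given
Fano variety is an old problem. It has been solved for surfaces, for
$\mathbb P^3$ \cite{CL}, and for threefolds of Picard number one \cite{LPT}.
In higher dimension, the results known to us describe special families or
particular components of the space of solutions (see \cite{Pym, MPS}).

In this paper we show that for most such $X$ nothing is left out: the Jacobi
identity by itself forces a Poisson-Lie symmetry, and this symmetry is unique
(Theorem \ref{main}). This holds for all flag varieties of Picard number at
least three, for ten exceptional ones of Picard number one, and for wonderful
compactifications in rank at least three. Thus we obtain a classification of
all Poisson structures on these varieties (Theorem \ref{list}), and we find
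the irreducible components of the non-triangular part of the space of Poisson
structures (Theorem \ref{comp}). The symmetry is also forced after
quantization. For a flag variety as above, deformations of the structure
sheaf correspond bijectively to deformations of the bialgebra $U(\g)$
(Theorem \ref{quant}).

Note that the passage from $r$-matrices to Poisson structures on $X$ is well
known, as is the passage from twists to star products; see \cite{DG} for flag
varieties and \cite{EL, LY} for wonderful compactifications. Our results are
the converse statements. For complete flag varieties, cohomology groups
closely related to those of Lemma \ref{onto} were computed by Vilonen and Xue
\cite{VX}. Polyvector fields on generalized Grassmannians were studied by
Belmans and Smirnov \cite{BS}. Our main tool for the Jacobi identity is
Kostant's description of $\Lambda\g$ \cite{Ko65, Ko00}.

Section \ref{rmat} fixes the class of varieties and recalls the Poisson
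structures given by $r$-matrices. The theorems are stated in Section
\ref{class}. Sections \ref{proof1} and \ref{proof2} contain the proofs of the
classical and the quantum results. In Section \ref{geom} we relate the space
of Poisson structures to the variety of Lagrangian subalgebras.

\section{Poisson structures defined by $r$-matrices} \label{rmat}

Fix a Cartan subalgebra $\h\subset\g$, simple roots
$\alpha_1,\dots,\alpha_\ell$, and root vectors $e_\alpha$. Let $\theta$ be
the highest root. Normalize the invariant form by $(\theta,\theta)=2$. We put
$\lambda_i=\langle\lambda,\alpha_i^\vee\rangle$, and we write
$\lambda\ge\mu$ if $\lambda-\mu$ is a sum of simple roots. A nonzero dominant
element of the root lattice contains every simple root with a positive
coefficient. If $\g$ is simply laced, such an element is $\ge\theta$.

Mark some of the simple roots. Let $\deg$ be the linear function equal to $1$
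on the marked simple roots and to $0$ on the others, and let
$\g=\bigoplus\g_k$ be the corresponding grading. Put $\p=\g_{\le0}$ and
$\n=\g_{>0}$. The Picard number of $G/P$ is the number of marked roots. Recall
that
\begin{equation} \label{gen}
 \g_k=[\g_1,\g_{k-1}] \quad (k\ge2), \qquad
 \g_k=[\g_{-1},\g_{k+1}] \quad (k<\deg\theta).
\end{equation}

Throughout the paper, a variety $X$ and a group $D$ acting on it are given by
one of the following two cases.
\begin{itemize}
\item[(F)] $X=G/P$ and $D=G$. Either the Picard number of $X$ is at least
three, or $\g$ is simply laced and $\deg\theta\ge3$.
\item[(W)] $X$ is the wonderful compactification of $G$ \cite{DP},
$D=G\times G$, and $\ell\ge3$.
\end{itemize}
Case (F) contains all complete flag varieties with $\ell\ge3$. In Bourbaki's
numbering it also contains $E_6/P_4$, $E_7/P_i$ ($3\le i\le5$) and $E_8/P_i$
($2\le i\le7$). In case (F) we have
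\begin{equation} \label{three}
 \deg\lambda\ge3 \quad \mbox{for every nonzero dominant $\lambda$ in the root
 lattice.}
\end{equation}

Let $\dd=\operatorname{Lie}D$, and let $T_X$ be the tangent sheaf. It is known
that
\begin{equation} \label{rigid}
 H^0(X,T_X)=\dd, \qquad H^i(X,T_X)=0 \quad (i>0);
\end{equation}
see \cite{Dem} for case (F) and \cite{BB, Br} for case (W).

The action gives maps $\Lambda^k\dd\to H^0(X,\Lambda^kT_X)$, $u\mapsto u_X$,
compatible with Schouten brackets. We equip $\dd$ with the invariant form,
taking the sum of the forms on the two factors in case (W). Let
$t\in S^2\dd$ be the inverse of this form, and let $\varphi\in\Lambda^3\dd$
correspond to the $3$-form $([x,y],z)$. We call $r\in\Lambda^2\dd$ an
{\it $r$-matrix} if
$$ [r,r]\in\C\varphi , $$
and we call it {\it triangular} if $[r,r]=0$.

One has $\varphi_X=0$ (see Section \ref{proof1}). So for an $r$-matrix $r$
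the bivector field $r_X$ is Poisson. The difference $\pi_r=r^R-r^L$ of the
right and left invariant extensions of $r$ is a Poisson-Lie structure on $D$,
and the action of $(D,\pi_r)$ on $(X,r_X)$ is Poisson. In case (F) this makes
$X$ a Poisson homogeneous space. In case (W) the bracket on $G$ considered in
\cite[\S4]{Kar} is the restriction of one of the structures $r_X$
(see \cite{EL}).

\section{Classification theorems} \label{class}

\begin{theorem} \label{main}
Let $X$ be as in {\rm (F)} or {\rm (W)}.

{\rm 1)} The map $r\mapsto r_X$ is a bijection from the set of $r$-matrices
onto the set of all Poisson structures on $X$.

{\rm 2)} For every Poisson structure on $X$ there is exactly one Poisson-Lie
structure on $D$ for which the action is Poisson.

{\rm 3)} The Poisson varieties $(X,r_X)$ and $(X,r'_X)$ are isomorphic iff
$r'=\sigma(r)$ for an automorphism $\sigma$ of $\dd$ that preserves the
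conjugacy class of the isotropy subalgebra of the open orbit.
\end{theorem}

\note The theorem fails in Picard number two. Let $X$ be the hypersurface
$\sum x_i\xi_i=0$ in $\mathbb P^{n-1}\times\mathbb P^{n-1}$, $n\ge4$, which is
a flag variety of $PGL_n$. The vector fields
$$ v=x_1\partial_{\xi_2}-x_2\partial_{\xi_1}, \qquad
   v'=\xi_3\partial_{x_4}-\xi_4\partial_{x_3} $$
commute and annihilate $\sum x_i\xi_i$. Their bidegrees are $(1,-1)$ and
$(-1,1)$. Hence $v\wedge v'$ descends to a nonzero Poisson structure on $X$.
It is an extremal vector of the module with highest weight
$\varpi_2+\varpi_{n-2}$, which does not occur in $\Lambda^2\mathfrak{sl}_n$.
So it is not of the form $r_X$. As in the proof of part 2) below, it follows
that it is not homogeneous for any Poisson-Lie structure.

\bigskip

Let $\Gamma$ be the set of simple roots of $\dd$. A {\it Belavin-Drinfeld
triple} is an isometric bijection $\tau:\Gamma_1\to\Gamma_2$ between subsets
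of $\Gamma$ such that every root of $\Gamma_1$ is taken out of $\Gamma_1$ by
some power of $\tau$. Extend $\tau$ to an isomorphism of the corresponding
semisimple subalgebras. Choose root vectors with $(e_\alpha,e_{-\alpha})=1$
and $\tau(e_\alpha)=e_{\tau\alpha}$. For positive roots write
$\alpha\prec\beta$ if $\beta=\tau^k\alpha$ with $k\ge1$. Set
$$ r_{\tau,s}=s+\frac12\sum_{\alpha>0}e_{-\alpha}\wedge e_\alpha
   +\sum_{\alpha\prec\beta}e_{-\alpha}\wedge e_\beta . $$
Here $a\wedge b=a\otimes b-b\otimes a$, and $s$ is an element of the exterior
square of the Cartan subalgebra of $\dd$ such that
$((\alpha-\tau\alpha)\otimes1)s=\frac12(\alpha+\tau\alpha)$ for
$\alpha\in\Gamma_1$. These $s$ form a nonempty affine space.

\begin{theorem} \label{list}
The Poisson structures on $X$ are exactly the bivector fields $r_X$ of the
following two kinds.

{\rm a)} $r\in\Lambda^2\mathfrak f$ is the inverse of a nondegenerate
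$2$-cocycle on a subalgebra $\mathfrak f\subset\dd$. The subalgebra and the
cocycle are uniquely determined.

{\rm b)} $r$ is $D$-conjugate to $c\,r_{\tau,s}$ with $c\in\C^*$.
\end{theorem}

Let $\mathcal P\subset H^0(X,\Lambda^2T_X)$ be the variety of all Poisson
structures. Let $Z_\tau\subset\mathcal P$ be the set of structures of kind b)
with a given $\tau$. Put $\alpha^*=-w_0\alpha$, where $w_0$ is the longest
element of the Weyl group, and define the triple
$\tau^*:\Gamma_2^*\to\Gamma_1^*$ by $\tau^*(\beta^*)=(\tau^{-1}\beta)^*$.

\begin{theorem} \label{comp}
For every $\tau$ the closure $\overline{Z}_\tau$ is an irreducible component
of $\mathcal P$, and
$$ \dim Z_\tau=\dim\dd+1+\frac{z(z-3)}2, \qquad z=|\Gamma\setminus\Gamma_1|. $$
One has $\overline Z_\tau=\overline Z_{\tau'}$ iff
$\tau'\in\{\tau,\tau^*\}$. All other components consist of structures of kind
{\rm a)}.
\end{theorem}

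\notes 1) For the complete flag variety of $PGL_4$ there are seven components
$\overline Z_\tau$. One has dimension $16$ and six have dimension $15$.

2) Components consisting of structures of kind a) do occur. For $n\ge7$ the
exterior square of an abelian subalgebra of $\mathfrak{sl}_n$ of dimension
$\lfloor n^2/4\rfloor$ has larger dimension than any $Z_\tau$. We do not
attempt to list the subalgebras $\mathfrak f$.

\bigskip

A {\it deformation} of $X$ is a sheaf $\mathcal A$ of flat, $\hbar$-adically
complete associative $\C[[\hbar]]$-algebras on $X$, together with an
isomorphism $\mathcal A/\hbar\mathcal A\simeq\OO_X$. Isomorphisms of
deformations, whether of $X$ or of a bialgebra, are required to be the
identity modulo $\hbar$.

Let $U=U(\dd)$, with coproduct $\Delta$ and counit $\varepsilon$, and put
$C^k=(\ker\varepsilon)^{\otimes k}$. An element $a\in U^{\otimes k}$ defines a
polydifferential operator $a_X$ on $\OO_X$: apply $a$ to
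$f_1\otimes\dots\otimes f_k$ and multiply. We call $a$ {\it negligible} if it
is $D$-invariant and $a_X=0$. For $J\in1+\hbar C^2[[\hbar]]$ put
$$ \Phi_J=J^{1,23}J^{2,3}\,(J^{12,3}J^{1,2})^{-1}, $$
where, as usual, $J^{12,3}=(\Delta\otimes1)(J)$, $J^{1,2}=J\otimes1$, and so
on. We call $J$ {\it admissible} if all coefficients of $\Phi_J-1$ are
negligible. In that case $f*g=J_X(f,g)$ is associative and defines a
deformation $\OO_J$ of $X$. Also $\Delta_J=J^{-1}\Delta J$ is coassociative,
so $U_J=(U[[\hbar]],\Delta_J)$ is a quantum group, and $\OO_J$ is a sheaf of
$U_J$-module algebras.

\begin{theorem} \label{quant}
Let $X$ be as in {\rm (F)} or {\rm (W)}.

{\rm 1)} Every deformation of $X$ is isomorphic to $\OO_J$ for an admissible
$J$. In particular, it is equivariant with respect to a quantum group.

{\rm 2)} If $\OO_J\simeq\OO_{J'}$, then $U_J\simeq U_{J'}$.

{\rm 3)} In case {\rm (F)}, the assignment $U_J\mapsto\OO_J$ is a bijection
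between isomorphism classes of formal deformations of the bialgebra $U(\g)$
and isomorphism classes of deformations of $X$.
\end{theorem}

\section{Proofs of Theorems \ref{main} and \ref{list}} \label{proof1}

Both theorems rest on the following statement.

\begin{proposition} \label{key}
The map $\Lambda^2\dd\to H^0(X,\Lambda^2T_X)$ is bijective. The kernel of the
map $\Lambda^3\dd\to H^0(X,\Lambda^3T_X)$ is $\C\varphi$.
\end{proposition}

Assume this for the moment. Every bivector field is $r_X$ for a unique $r$,
and $[r_X,r_X]=[r,r]_X$ vanishes iff $[r,r]\in\C\varphi$. This is part 1) of
Theorem \ref{main}.

By Whitehead's lemma, every Poisson-Lie structure on $D$ has the form
$\pi_{r'}$ with $r'\in\Lambda^2\dd$. The action of $(D,\pi_{r'})$ on $(X,\pi)$
is Poisson iff $\pi-r'_X$ is $D$-invariant. There are no nonzero invariant
bivector fields, since $(\Lambda^2\dd)^D=0$. This gives part 2).

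By (\ref{rigid}), an automorphism of $X$ induces an automorphism of $\dd$. It
preserves the open orbit and permutes its isotropy subalgebras. Conversely, an
automorphism $\sigma$ as in part 3) induces an automorphism of the open orbit,
because the isotropy groups are the normalizers of their Lie algebras. In case
(W) it extends to $X$ by the uniqueness of the wonderful compactification.
This gives part 3).

Theorem \ref{list} now follows from two known descriptions. Triangular
$r$-matrices are the elements in a), by \cite{Dr83}. The other $r$-matrices
are the nonzero multiples of those $r$ for which $r+t/2$ satisfies the
classical Yang-Baxter equation. These are the elements in b), by \cite{BD}
(for $\dd=\g\oplus\g$ see also \cite{Kar, Del}).

Proposition \ref{key} is the combination of Lemmas \ref{onto}, \ref{kernel}
and \ref{wonder}.

\begin{lemma} \label{onto}
In case {\rm (F)} the map $\Lambda^2\g\to H^0(X,\Lambda^2T_X)$ is surjective.
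\end{lemma}

\pf We denote a $P$-module and the associated bundle on $X$ by the same
symbol, so that $T_X=\g/\p$. By (\ref{rigid}) the bundle $\p$ has no
cohomology, and hence neither has $\p\otimes\g$. The Koszul complex
$$ 0\to S^2\p\to\p\otimes\g\to\Lambda^2\g\to\Lambda^2(\g/\p)\to0 $$
therefore identifies the cokernel of our map with $H^2(X,S^2\p)$.

Suppose that a module of highest weight $\lambda$ occurs in this cokernel.
Then $\lambda\ne0$, since $\Lambda^2(\g/\p)$ has no zero weight. Pull $S^2\p$
back to the complete flag variety and filter it by line bundles. Bott's
theorem \cite{Bott} gives $i\ne j$ such that
$$ \mu=s_is_j(\lambda+\rho)-\rho $$
is a weight of $S^2\p$. Thus $\mu=\beta+\gamma$, where each of $\beta,\gamma$
is zero or a root of degree $\le0$.

For $k\ne i,j$ the coefficient of $\alpha_k$ in $\mu$ is the same as in
$\lambda$, so it is positive. Then $\alpha_k$ occurs in one of $\beta,\gamma$
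that is a positive root. This root has degree zero, so $\alpha_k$ is not
marked. Hence at most two roots are marked, and the lemma is proved when the
Picard number is at least three.

Now let $\g$ be simply laced. Write
$$ \nu=\lambda-a\alpha_j,\quad a=\lambda_j+1, \qquad
   \mu=\nu-b\alpha_i,\quad b=\nu_i+1\ge1 . $$
If $b=1$, then $\alpha_i\perp\alpha_j$ and we may interchange $i$ and $j$. So
we may assume that $b\ge2$ or $a=b=1$. In the latter case
$\deg\lambda\le\deg\mu+2\le2$, contrary to (\ref{three}).

If $b\ge2$, then $\mu_i=-b-1\le-3$. So one of $\beta,\gamma$ equals
$-\alpha_i$, say $\beta$. Then $\gamma_i=1-b$, and
$\nu=\gamma+(b-1)\alpha_i=s_i\gamma$ is a root. Since $\nu_j=-a-1\le-2$, we
get $\nu=-\alpha_j$ and $a=1$. Thus $\lambda=0$, a contradiction. \qed

For the next lemma we need two facts. We identify $\Lambda^k\g$ with the
space of alternating $k$-forms on $\g$, and denote by $d$ the
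Chevalley-Eilenberg differential. The forms $e_\alpha^*$ are dual to the root
vectors and vanish on $\h$.

The first fact is Kostant's theorem \cite{Ko65, Ko00}:
$$ \Lambda^k\g=A_k\oplus(d\g\wedge\Lambda^{k-2}\g), $$
and the two summands have no irreducible constituent in common. The module
$A_k$ is multiplicity free. Its lowest weight vectors are the forms
$e^*_{\beta_1}\wedge\dots\wedge e^*_{\beta_k}$, where
$e_{\beta_1},\dots,e_{\beta_k}$ span an abelian ideal of the Borel subalgebra.
For $k=2$ these are $e_\theta^*\wedge e^*_{\theta-\alpha}$, where $\alpha$ is
simple and $\theta-\alpha$ is a root. Here $2\theta-\alpha$ has squared length
$5$ or $6$.

The second fact is the decomposition of $S^2\g$ for $\ell\ge3$
\cite[Table 5]{OV}. This module is multiplicity free, and its nonzero highest
weights are $2\theta$, some weights of squared length $4$, and
\begin{equation} \label{exc}
 \theta \ \mbox{ in type $A_\ell$}, \qquad
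 \epsilon_1+\epsilon_2 \ \mbox{ in type $C_\ell$}, \qquad
 \epsilon_1+\epsilon_2+\epsilon_3 \ \mbox{ in type $B_3$}.
\end{equation}
In particular, $S^2\g$ and $A_2$ have no constituent in common.

\begin{lemma} \label{kernel}
In case {\rm (F)} the kernel of $\Lambda^k\g\to H^0(X,\Lambda^kT_X)$ is zero
for $k=2$ and is $\C\varphi$ for $k=3$.
\end{lemma}

\pf A form $\omega$ gives a polyvector field that vanishes at the base point
iff $\omega$ vanishes on $\p^\perp=\g_{<0}$. The kernel is a $G$-submodule.
The invariants are zero for $k=2$ and are $\C\varphi$ for $k=3$, and $\varphi$
vanishes on $\g_{<0}$. So it is enough to show that no highest weight vector
of nonzero weight vanishes on $\g_{<0}$. After applying the Chevalley
involution, we must prove the following:
$$ \mbox{a lowest weight vector $\omega$ of weight $-\lambda\ne0$ does not
   vanish on $\n$.} $$

Let $\omega\in A_k$, $k\le3$. Each $\beta_i$ is obtained from $\theta$ by
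subtracting at most two simple roots. So $\deg\beta_i\ge1$ by (\ref{three}),
and $\omega|_\n\ne0$. If $k=2$ and $\omega\in d\g$, then $\omega$ is a
multiple of $de_\theta^*$. It is nonzero on $\n$ because
$e_\theta\in[\n,\n]$.

It remains to consider $\omega\in d\g\wedge\g$. Then
\begin{equation} \label{omega}
 \omega(x,y,z)=B([x,y],z)+B([y,z],x)+B([z,x],y),
\end{equation}
where $B$ is a bilinear form, which we can choose to be a lowest weight vector
of weight $-\lambda$. The component of $B$ in $d\g$ contributes nothing, by
the Jacobi identity. So we may assume that $B\in A_2$ or $B\in S^2\g$.

{\it Case 1: $B\in A_2$ or $\lambda=2\theta$.} Here $B(e_\eta,e_\theta)\ne0$,
where $\eta$ is $\theta-\alpha$ or $\theta$. Since $\deg\eta\ge2$, we have
$e_\eta=[x,y]$ with $x,y\in\n$ by (\ref{gen}). As $e_\theta$ is central in
$\n$, we get $\omega(x,y,e_\theta)=B(e_\eta,e_\theta)\ne0$.

In the other cases $B$ is symmetric. If a root $\beta$ is orthogonal to
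$\lambda$, then $e_\beta$ annihilates $B$. It follows that
\begin{equation} \label{inv}
 \begin{array}{ll}
 B([z,x],y)=B([x,y],z) & \mbox{if $x=e_\beta$, $\beta\perp\lambda$,}\\[2pt]
 B([y,z],x)=B([x,y],z) & \mbox{if $y=e_\gamma$, $\gamma\perp\lambda$.}
 \end{array}
\end{equation}

{\it Case 2: $(\lambda,\lambda)=4$.} Put $N=\deg\lambda\ge3$. The form $B$
pairs $\g_a$ with $\g_{N-a}$ and is annihilated by $\g_{-1}$. By (\ref{gen}),
if $B(\g_a,\g_{N-a})\ne0$ and $a<\deg\theta$, then
$B(\g_{a+1},\g_{N-a-1})\ne0$. By symmetry, $B(\g_a,\g_{N-a})\ne0$ whenever
both indices are at most $\deg\theta$.

Take $a=\min(\deg\theta,N-1)$. Then $a\ge2$ and $1\le N-a\le\deg\theta$. Using
(\ref{gen}) again, we find root vectors $x=e_\beta$, $y=e_\gamma$, $z=e_\delta$
in $\n$ with $B([x,y],z)\ne0$.

Since $\lambda$ is not a root, $B$ pairs only root vectors $e_\eta,e_{\eta'}$
with $\eta+\eta'=\lambda$. The sum of a long and a short root has odd squared
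length ($G_2$ does not occur). So $\eta$ and $\eta'$ have the same length, and
$(\eta,\lambda)=(\eta',\lambda)=2$. In particular
$(\beta+\gamma,\lambda)=2$.

If the second term of (\ref{omega}) is nonzero, then $(\beta,\lambda)=2$. So
$\gamma\perp\lambda$, and this term equals the first one by (\ref{inv}). The
same argument applies to the third term. Hence $\omega(x,y,z)$ is a positive
integer multiple of $B([x,y],z)$, and it is nonzero.

{\it Case 3: $\lambda$ is one of the weights {\rm (\ref{exc})}.} In type $B_3$
all simple roots are marked. Take $x=e_{\epsilon_2-\epsilon_3}$,
$y=e_{\epsilon_1+\epsilon_3}$, $z=e_{\epsilon_3}$. Then $[y,z]=0$, so
$\omega(x,y,z)=2B([x,y],z)$ by (\ref{inv}). The vector $[x,y]$ is a nonzero
multiple of $e_\theta$. It generates $\g$ under the negative root vectors,
which annihilate $B$. So $B(e_\theta,\cdot)\ne0$, which means that
$B(e_\theta,z)\ne0$.

In types $A_\ell$ and $C_\ell$ we use the defining representation. Up to a
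scalar, $B(x,y)$ is the matrix entry of $xy+yx$ of weight $\lambda$ in the
first row. So $\omega(x,y,z)$ is twice the same entry of
$$ x[y,z]+y[z,x]+z[x,y]. $$
In type $A_\ell$ the parabolic has at least four diagonal blocks. Choose
indices $1<a<b<\ell+1$ in four different blocks, and take the matrix units
$x=E_{1a}$, $y=E_{ab}$, $z=E_{b,\ell+1}$. The entry equals $1$.

In type $C_\ell$ at least two of $\alpha_1,\dots,\alpha_{\ell-1}$ are marked.
So there are $1<a<b$ with
$\deg\epsilon_1>\deg\epsilon_a>\deg\epsilon_b\ge0$. Take
$x=e_{\epsilon_1-\epsilon_a}$, $y=e_{\epsilon_a-\epsilon_b}$,
$z=e_{\epsilon_2+\epsilon_b}$; these lie in $\n$. The first rows of $y$ and $z$
are zero, so only $x[y,z]$ contributes. Since $[y,z]$ is a nonzero multiple of
$e_{\epsilon_2+\epsilon_a}$, this product takes the basis vector of weight
$-\epsilon_2$ to a nonzero vector of weight $\epsilon_1$. So the entry is
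nonzero. \qed

\begin{lemma} \label{wonder}
Proposition {\rm \ref{key}} holds in case {\rm (W)}.
\end{lemma}

\pf {\it Kernels.} We have
$\Lambda^k\dd=\bigoplus_{a+b=k}\Lambda^a\g\boxtimes\Lambda^b\g$. On
$G\subset X$ the element $u\boxtimes v$ gives $(-1)^au^R\wedge v^L$. For
$k\le3$ each summand is mapped injectively. This is clear if $a$ or $b$ is
zero. In the other cases the summand is multiplicity free, and each
constituent contains some $u\boxtimes v$ with $u\wedge v\ne0$.

For $k=2$ different summands have no common constituents, so the kernel is
zero. For $k=3$ there are just two coincidences. The first is the trivial
module. The invariant $3$-vector of $\g$ has the same left and right
extensions, so the invariant part of the kernel is exactly $\C\varphi$. The
second is $\g\boxtimes\g$, which occurs as $d\g\boxtimes\g$ and as
$\g\boxtimes d\g$. If it occurred in the kernel, evaluation at $1\in G$ would
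give $dx\wedge y=c\,x\wedge dy$ for all $x,y\in\g$ and a constant $c$. Then
$x\wedge dx\wedge y=0$ for all $y$, so $x\wedge dx=0$. This is false for
$0\ne x\in\h$.

{\it Surjectivity.} Let $N_\pm$ be the maximal unipotent subgroups of $G$ and
$H$ its maximal torus. Let $\pi\ne0$ be a bivector field on $X$ that is an
eigenvector of $H\times H$, invariant under left translations by $N_-$ and
right translations by $N_+$. Such fields generate $H^0(X,\Lambda^2T_X)$ as a
$D$-module, so it suffices to show that $\pi$ comes from $\Lambda^2\dd$.

In the left trivialization $\pi$ is a function $G\to\Lambda^2\g$. By the
Peter-Weyl theorem,
$$ \pi(g)=(v_\mu^*\otimes1)(g\otimes1)w. $$
Here $V_\mu$ is an irreducible $G$-module, $v_\mu^*$ is its highest weight
coordinate, and $w\in V_\mu\otimes\Lambda^2\g$ is a highest weight vector of
some weight $\lambda$. If $\mu=0$, then $\pi$ is left invariant, and if
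$\lambda=0$, then it is right invariant. In both cases we are done, so let
$\lambda,\mu\ne0$.

The vector $b=\pi(1)$ determines $\pi$ and has weight $\lambda-\mu$. By
\cite{PRV} it satisfies, for all $i$, the equations
\begin{equation} \label{prv}
 e_{\alpha_i}^{\,\mu_i+1}b=0, \qquad e_{-\alpha_i}^{\,\lambda_i+1}b=0,
\end{equation}
which are equivalent to each other by $\mathfrak{sl}_2$-theory. For $h\in H$
we have $\pi(h)=\mu(h)b$.

By \cite{DP}, $X$ contains an open subset $N_-\times\mathbb A^\ell\times N_+$,
where $\mathbb A^\ell\supset H$ has the coordinates $\alpha_i(h)^{-1}$. Along
$\mathbb A^\ell$ the bundle $T_X$ has a frame which, on $H$ and in the left
trivialization, is
$$ e_\beta, \qquad \gamma(h)\,e_{-\gamma}, \qquad \alpha_i(h)\,\varpi_i^\vee
   \qquad (\beta,\gamma>0). $$
Define
$$ o(e_\beta)=0, \quad o(e_{-\gamma})=\gamma, \quad o(\varpi_i^\vee)=\alpha_i;
 \qquad
 o'(e_\beta)=\beta, \quad o'(e_{-\gamma})=0, \quad o'(\varpi_i^\vee)=\alpha_i. $$
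Since $\pi$ is regular on $\mathbb A^\ell$, every monomial $u\wedge v$ that
occurs in $b$ satisfies $o(u)+o(v)\ge\mu$. Adding the weight $\lambda-\mu$ of
this monomial, we also get $o'(u)+o'(v)\ge\lambda$. Both $\lambda$ and $\mu$
involve all $\ell\ge3$ simple roots. So one of $u,v$ is a negative root vector
and the other is a positive one:
$$ b=\sum c_\beta\,e_\beta\wedge e_{-\gamma}, \qquad
   \beta-\lambda=\gamma-\mu\ge0 . $$

None of these $\beta,\gamma$ is simple. Hence the operators in (\ref{prv})
keep the first factor positive and the second factor negative. Take a minimal
$\beta$ with $c_\beta\ne0$. In the second equation of (\ref{prv}), the term
$(e_{-\alpha_i}^{\lambda_i+1}e_\beta)\wedge e_{-\gamma}$ cannot cancel with any
other. So $e_{-\alpha_i}^{\lambda_i+1}e_\beta=0$, that is,
$$ \beta_i+p_i\le\lambda_i, \qquad
   p_i=\max\{p \mid \beta+p\alpha_i \mbox{ is a root}\}. $$
Thus $\lambda-\beta$ is dominant. As it is $\le0$, it is zero. Then all $p_i$
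vanish, and $\beta=\lambda=\theta$.

Consequently $b$ is a multiple of $e_\theta\wedge e_{-\mu}$. The first
equation of (\ref{prv}) gives $\mu=\theta$ in the same way. So $\pi$ is a
multiple of the image of $e_{-\theta}\boxtimes e_\theta\in\Lambda^2\dd$. \qed

\section{Proof of Theorem \ref{quant}} \label{proof2}

We argue order by order in $\hbar$, in the manner of Drinfeld \cite{Dr89}.
The spaces $C^k$ form a complex with the co-Hochschild differential $\delta$:
$$ \delta a=a\otimes1-\Delta a+1\otimes a \quad (k=1), \qquad
   \delta\chi=\chi^{2,3}-\chi^{12,3}+\chi^{1,23}-\chi^{1,2} \quad (k=2), $$
and so on. Antisymmetrization $\Alt$ identifies $H^k(C)$ with $\Lambda^k\dd$
\cite[\S2]{Dr89}. The map $a\mapsto a_X$ takes $\delta$ to the Hochschild
differential of $\OO_X$, and $\Alt$ annihilates Hochschild coboundaries.

In case (F) every invariant $a\in C^k$ is negligible. Indeed, $a_X$ is
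determined by its value at the base point, which is an element of weight zero
in $(U/U\p)^{\otimes k}\simeq U(\n)^{\otimes k}$. Such an element is a scalar,
and the scalar is zero because $a_X$ annihilates constants.

\begin{lemma} \label{exact}
Let $k=2$ or $3$ and $\psi\in C^k$. Suppose that $\delta\psi$ is negligible and
$\Alt\psi_X=0$. Then $\psi=\delta\chi+\kappa$, where $\chi\in C^{k-1}$ and
$\kappa\in C^k$ is negligible.
\end{lemma}

\pf Write $\psi=\psi_0+\psi_1$, where $\psi_0$ is invariant and $\psi_1$ lies
in the sum of the nontrivial isotypic components. By equivariance both
summands satisfy the hypotheses, and $\delta\psi_1=0$. The element
$\Alt\psi_1\in\Lambda^k\dd$ has no invariant component and vanishes on $X$. By
Proposition \ref{key} it is zero, so $\psi_1$ is a coboundary.

In case (F) the element $\psi_0$ is negligible. In case (W) it defines a
bi-invariant operator on $G$. This operator equals $\bar\psi_X$ for a unique
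$G$-invariant $\bar\psi\in C^k$ that involves only the second summand of
$\dd$. Such elements act faithfully on $G$, so $\delta\bar\psi=0$ and
$\Alt\bar\psi=0$. Hence $\bar\psi$ is a coboundary, and $\psi_0-\bar\psi$ is
negligible. \qed

Let $\mathcal G_k$ be the set of elements of $1+\hbar U^{\otimes k}[[\hbar]]$
all of whose nonconstant coefficients are negligible. These are the invariant
elements, congruent to $1$, that define the operator of multiplication on
$\OO_X$. So $\mathcal G_k$ is a group. Applying $\Delta$ to one factor, or
adjoining a factor $1$, maps $\mathcal G_k$ into $\mathcal G_{k+1}$.

\medskip

{\it Proof of part} 1). Let $\mathcal A$ be a deformation of $X$. Suppose we
have $J$ that is admissible modulo $\hbar^n$ and an isomorphism
$\iota:\mathcal A/\hbar^n\to\OO_J/\hbar^n$. For $n=1$ take $J=1$. We shall
change $J$ in order $\hbar^n$ and lift $\iota$ to the next order. Passing to
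the limit then proves the assertion. All computations below are modulo
$\hbar^{n+1}$.

Write $\Phi=\Phi_J=\Phi_0+\hbar^n\psi$, with $\Phi_0\in\mathcal G_3$ and
$\psi\in C^3$. Then $\Phi^{1,2,3}$ commutes with $J^{123,4}$, and
$\Phi^{2,3,4}$ commutes with $J^{1,234}$. Comparing the five bracketings of
four factors, we obtain the pentagon identity
$$ \Phi^{1,2,34}\Phi^{12,3,4}=\Phi^{2,3,4}\Phi^{1,23,4}\Phi^{1,2,3}. $$
If $\Phi$ is replaced by $\Phi_0$, both sides lie in $\mathcal G_4$, so their
difference has negligible coefficients. Therefore $\delta\psi$ is negligible.

The product $*$ defined by $J$ satisfies
$f*(g*h)-(f*g)*h=\hbar^n\psi_X(f,g,h)$. Over an affine open set $V$, lift
$\iota$ to an isomorphism of $\C[\hbar]/\hbar^{n+1}$-modules. It carries the
product of $\mathcal A(V)$ to an associative product $f*g+\hbar^nc(f,g)$. Thus
$\psi_X$ is, up to sign, the Hochschild coboundary of $c$, and
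$\Alt\psi_X=0$. By Lemma \ref{exact}, $\psi=\delta\chi+\kappa$ with $\kappa$
negligible. Replacing $J$ by $J-\hbar^n\chi$, we make $J$ admissible modulo
$\hbar^{n+1}$.

Now $c$ is a Hochschild $2$-cocycle, so $c(f,g)-c(g,f)$ is a bivector field
on $V$. It does not depend on the chosen lift of $\iota$, because commutators
are divisible by $\hbar$. These fields therefore glue to a bivector field on
$X$. By Proposition \ref{key} it equals $r_X$ for some $r\in\Lambda^2\dd$.
Replace $J$ by $J+\hbar^nr/2$. Since $\delta r=0$, this keeps $J$ admissible
modulo $\hbar^{n+1}$, and it makes $c$ symmetric.

As $V$ is smooth, a symmetric cocycle is a coboundary, by the
Hochschild-Kostant-Rosenberg theorem. So $\iota$ lifts to an isomorphism of
the algebras of sections over $V$, and by Ore localization to an isomorphism
of sheaves on $V$. The local lifts form a torsor under $T_X$. By
(\ref{rigid}) there is a global lift.

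\medskip

{\it Proof of part} 2). For $u\in1+\hbar C^1[[\hbar]]$ and
$K\in\mathcal G_2\cap(1+\hbar C^2[[\hbar]])$ put
\begin{equation} \label{gauge}
 J^{u,K}=K\,\Delta(u)\,J\,(u\otimes u)^{-1}.
\end{equation}
The element $\Phi$ attached to $J^{u,K}$ is
$K^{1,23}K^{2,3}\Phi_J(K^{12,3}K^{1,2})^{-1}$, so admissibility is preserved.
The action of $u$ is an isomorphism $\OO_J\to\OO_{J^{u,K}}$, and conjugation
by $u$ is an isomorphism $U_J\to U_{J^{u,K}}$.

Let $\iota:\OO_J\to\OO_{J'}$ be an isomorphism. Suppose that, modulo
$\hbar^{n+1}$, we have $J'=J+\hbar^n\chi$ and $\iota=1+\hbar^nc$. Then
$\delta\chi$ is negligible, being the coefficient of $\hbar^n$ in
$\Phi_{J'}-\Phi_J$. Also $\chi_X$ is, up to sign, the coboundary of $c$, so
$\Alt\chi_X=0$. By Lemma \ref{exact}, $\chi=\delta a+\kappa$ with $\kappa$
negligible. Transform $J'$ by $u=1+\hbar^na$, $K=1-\hbar^n\kappa$, and compose
$\iota$ with $u$. This makes $\chi=0$.

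Then $c$ is a derivation of $\OO_X$, so $c=x_X$ with $x\in\dd$ by
(\ref{rigid}). A further transformation by $u=1-\hbar^nx$ gives $J'\equiv J$
and $\iota\equiv1$ modulo $\hbar^{n+1}$. The product of all these
transformations converges. Hence $J$ and $J'$ are related by (\ref{gauge}),
and $U_J\simeq U_{J'}$.

\medskip

{\it Proof of part} 3). By Whitehead's lemmas, every formal deformation of the
bialgebra $U(\g)$ is isomorphic to $(U[[\hbar]],J^{-1}\Delta J)$ for some
$J\in1+\hbar C^2[[\hbar]]$, and every automorphism of the algebra $U[[\hbar]]$
congruent to the identity is inner (see \cite{Dr89}). Coassociativity means
that $\Phi_J$ is invariant. In case (F) this is the same as admissibility.

An isomorphism $U_J\to U_{J'}$ is conjugation by some $u$ with
$\varepsilon(u)=1$. Then $K=\Delta(u)^{-1}J'(u\otimes u)J^{-1}$ is invariant,
so $K\in\mathcal G_2$ and $J'=J^{u,K}$. Therefore $\OO_J\simeq\OO_{J'}$, and
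the assignment in part 3) is well defined. It is surjective by part 1) and
injective by part 2). \qed

\section{A geometric interpretation} \label{geom}

We now describe the non-triangular Poisson structures on $X$ in terms of
Lagrangian subalgebras and prove Theorem \ref{comp}. The dimension count is
the one made by Evens and Lu \cite{EL} for the variety of all Lagrangian
subalgebras.

Let $\mathcal S$ be the set of $r\in\Lambda^2\dd$ such that $r+t/2$ satisfies
the classical Yang-Baxter equation. Every non-triangular $r$-matrix is a
multiple of an element of $\mathcal S$, which is unique up to sign. Equip
$\dd\times\dd$ with the difference of the forms on the two factors. Regarding
$r$ as an operator on $\dd$, put
$$ \lag_r=\{(rx+\tfrac12x,\ rx-\tfrac12x) \mid x\in\dd\}. $$
The map $r\mapsto\lag_r$ identifies $\mathcal S$ with the open set of
Lagrangian subalgebras of $\dd\times\dd$ that are transversal to the diagonal
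\cite{BD}. By Theorem \ref{main}, the non-triangular Poisson structures on $X$,
taken up to scaling, are therefore parametrized by this open set modulo the
interchange of the two factors.

By \cite[Proposition 3.1]{Kar}, Lagrangian subalgebras of $\dd\times\dd$
correspond bijectively to quadruples $(\mathfrak q,\mathfrak q',\eta,\lag_0)$.
Here $\mathfrak q,\mathfrak q'$ are parabolic subalgebras, and $\eta$ is an
isometric isomorphism between the semisimple parts of their Levi quotients.
The last entry $\lag_0$ is a Lagrangian subspace in the product of the centers
of these quotients. Call the $(D\times D)$-orbit of
$(\mathfrak q,\mathfrak q',\eta)$ the {\it type} of the subalgebra.

For $r=r_{\tau,s}$ the two parabolic subalgebras have the Levi diagrams
$\Gamma_1$ and $\Gamma_2$, and $\eta$ is given by $\tau$. Hence the type of
$\lag_r$ and the triple $\tau$ determine each other. Let
$\mathcal S_\tau\subset\mathcal S$ be the set of all $D$-conjugates of the
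elements $r_{\tau,s}$ with $\tau$ fixed. These sets are irreducible, and they
form a partition of $\mathcal S$. Conjugating $-r_{\tau,s}$ by $w_0$, we see
that $-\mathcal S_\tau=\mathcal S_{\tau^*}$. In particular
$Z_\tau=Z_{\tau^*}$.

Put $z=|\Gamma\setminus\Gamma_1|$, so that $z\ge1$. The orbit of
$(\mathfrak q,\mathfrak q',\eta)$ has dimension $\dim\dd-z$, and its
stabilizer fixes $\lag_0$. The subspaces $\lag_0$ form a variety of pure
dimension $z(z-1)/2$. The set $\mathcal S_\tau$ is open in the variety of all
subalgebras of its type. Allowing for the scalar $c$, we get
$$ \dim Z_\tau=\dim\dd-z+\frac{z(z-1)}2+1, $$
which is the formula of Theorem \ref{comp}.

The normalizer of $\lag_r$ in $\dd\times\dd$ has dimension $\dim\dd+z$ and
contains $\lag_r$, which is a complement to the diagonal. So it meets the
diagonal in dimension $z$. This means that every point of $Z_\tau$ has a
stabilizer of dimension $z$ in $D$.

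Suppose that $Z_\tau\subset\overline Z_{\tau'}$. By semicontinuity of the
dimension of the stabilizer, $z\ge z'$. The function $z(z-3)$ is nondecreasing
on the positive integers, so $\dim Z_\tau\ge\dim Z_{\tau'}$. Hence
$\overline Z_\tau=\overline Z_{\tau'}$. The dense constructible subsets
$Z_\tau$ and $Z_{\tau'}$ then meet. So $\mathcal S_{\tau'}$ meets
$\pm\mathcal S_\tau$, that is, $\tau'\in\{\tau,\tau^*\}$.

The non-triangular structures form an open subset of $\mathcal P$, and this
subset is the union of the finitely many irreducible sets $Z_\tau$. Therefore
the $\overline Z_\tau$ are exactly the components of $\mathcal P$ that meet
it. Theorem \ref{comp} is proved. \qed

\end{document}
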